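# Superlinear convergence in black-box nonsmooth convex optimization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic, parameter-free algorithm that uses only function values and subgradients and converges superlinearly, counting every oracle call, on every subanalytic convex function with a nonempty bounded set of minimizers. It reaches accuracy $\varepsilon$ in $O((\log\log\frac1\varepsilon)^2)$ calls, with no growth, uniqueness or nondegeneracy assumption. At typical minimizers, which include those of generic semialgebraic problems, the bound improves to $O(\log\log\frac1\varepsilon)$, and this is optimal.

## 1. Introduction

Throughout, $f:\mathbb R^n\to\mathbb R$ is convex, its set of minimizers is nonempty and bounded, and $f^*=\min f$. An oracle call at $x$ returns $f(x)$ and an arbitrary $g\in\partial f(x)$. For a given algorithm, $N(\varepsilon)$ is the number of calls after which some query satisfies $f(x)-f^*\le\varepsilon$, whatever subgradients the oracle returns. Convergence is R-superlinear if $N(\varepsilon)=o(\log\frac1\varepsilon)$.

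Cutting-plane methods give $N(\varepsilon)=O(n\log\frac1\varepsilon)$, which is optimal over all convex functions [14]. Whether a black-box method can be superlinear on the nonsmooth functions that arise in applications has been asked since the 1970s; see the history in [12]. Lewis and Wylie [7] call it "an elusive goal".

### Previous results

- Lemaréchal and Mifflin [6] obtained superlinear convergence for $n=1$, under additional assumptions.
- The $\mathcal{VU}$-algorithm of Mifflin and Sagastizábal [11] is superlinear in its serious steps, under structural assumptions. The calls made in null steps are not counted.
- Charisopoulos and Davis [2] obtained superlinear convergence in oracle calls for semismooth functions with *sharp* growth and *known* $f^*$. They ask for a parameter-free variant.
- Lewis and Wylie [7] obtained local quadratic convergence for nondegenerate finite maxima of smooth functions. They need Hessians and the number of active pieces.
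- Gebken and Ulbrich [5] treat growth of order $p$ using derivatives of order at least $p$. Their rate is superlinear in serious steps, and in oracle calls for certain finite maxima. With a first-order oracle this again requires sharp growth.
- For first-order methods on structured nonsmooth functions with quadratic growth, the known rates are nearly linear [3] or linear [9, 16].

To my knowledge, no first-order black-box method was known to be superlinear in oracle calls even for nondegenerate finite maxima of smooth strongly convex functions.

### New results

Call $f$ **tame** if its restrictions to balls are definable in some polynomially bounded o-minimal structure [15]. Every semialgebraic or subanalytic convex function is tame. This covers functions built from analytic functions, maxima, $\ell_p$ norms and eigenvalues of symmetric matrices.

**Theorem 1.** There is a deterministic algorithm, whose only input is $n$, such that for every tame $f$ and all $\varepsilon\le e^{-4}$,
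$$N(\varepsilon)\le C_f\,(\log\log\tfrac1\varepsilon)^2 .$$

Call a minimizer $x^*$ **typical** if there is an orthogonal splitting $\mathbb R^n=U\oplus V$ such that
$$f(x^*+u+v)-f^*\asymp |u|^2+|v|\qquad(u\in U,\ v\in V\text{ small}).\tag{1}$$
Sharp minimizers are the case $U=0$. Call $f$ **composite** if $f=f^*+\sigma\circ\Phi$ near $x^*$, where $\sigma$ is finite and sublinear, $\Phi$ is $C^3$, and $\Phi(x^*)=0$. Finite maxima of $C^3$ functions are composite.

**Theorem 2.** There is a deterministic algorithm, whose only input is $n$, such that
$$N(\varepsilon)\le C_f\log\log\tfrac1\varepsilon\qquad(\varepsilon\le e^{-4})$$
whenever $f$ has a typical minimizer and is tame or composite. In the composite case, a variant needs at most $130(n^2+n+1)\log_2\log\frac1\varepsilon+O(1)$ calls, where only the additive term depends on $f$ and on the oracle.

**Theorem 3.** For every deterministic algorithm there is a real-analytic, strongly convex $f$ with $N(\varepsilon)\ge\log_4\log\frac1\varepsilon-O(1)$.

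Interleaving the algorithms gives one method with all of these upper bounds, up to a constant factor. The case $U=0$ of Theorem 2 answers the question of [2] for tame convex functions with a unique minimizer.

Condition (1) is generic. By [4], after almost any linear perturbation of a semialgebraic $f$, a minimizer $x^*$ has three properties: growth is at least quadratic; $0\in\operatorname{ri}\partial f(x^*)$; and $f$ is smooth along a smooth manifold through $x^*$ with normal space $V=\operatorname{span}\partial f(x^*)$. The first two give the lower bound in (1). The third gives the upper bound, because $x^*+u+v$ is within $O(|u|^2+|v|)$ of the manifold.

**Scope.** These are oracle bounds for a fixed function, in exact real arithmetic. The constants may be very large and, unlike those of [3], depend on the dimension. Between calls, the algorithms use linear algebra, matrix exponentials, and linear or semidefinite programs of size $O(n^2)$ for fixed values of the guessed constants. I do not know whether the square in Theorem 1 is necessary.

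### Approach

Our rule for restarting parallel copies (Section 2) is adapted from the restarting level-set method of Lin, Soheili, Ma and Nadarajah [8]. That method replaces $f^*$ by a level that approaches it from below. The condition that makes a level valid cannot be checked, so it runs copies in parallel and lets observed progress trigger restarts at a new precision.

Here the parallel copies make the algorithms parameter-free, and the restarts give the explicit constant in Theorem 2. The main new fact is that every tame convex function satisfies an approximate *Euler identity*
$$f(x)-f^*\approx\langle g,W(x-x^*)\rangle,\qquad g\in\partial f(x),$$
for a fixed matrix $W$. The case $W=I$ is semismoothness [1], on which [2] relies. The identity is linear in the
$$d=n^2+n+1$$
unknowns $(W,Wx^*,f^*)$. We choose the lowest level consistent with the identities observed so far. Either this choice gives a superlinear step, or it exposes a new identity that removes almost all remaining candidates. This dichotomy is related to the lemma of alternatives in [2] and to the optimism principle for linear bandits.

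## 2. Tools

Constants $c,C$ and those in $O(\cdot)$ may depend on $f$ and $n$, but not on the copy index $j$ below.

**Tameness.** Sets given by first-order formulas in definable data are definable. We also use two standard facts [10, 15].

- **(T1)** In a definable family of subsets of $\mathbb R$, the number of components is uniformly bounded. In a definable family of functions of one variable, each function is piecewise $C^1$ and monotone, with a uniformly bounded number of pieces.
- **(T2)** A definable function of $t\downarrow0$ is eventually zero or asymptotic to $ct^a$, where $c\neq0$ and $t^a$ is definable. In particular, if it tends to $0$, it is $O(t^\beta)$ for some $\beta>0$.

**Parallel copies.** Each algorithm consists of copies $j=2,3,\dots$. Unless it aborts, a copy produces states $k=0,1,\dots$. State $k$ has a value $r_k$ and *claims* that $f^*\ge r_k-\varepsilon_k$, where $\varepsilon_k\to0$. For $k\ge1$, a point with $f\le r_k$ has been queried. A copy is *sound* if it never aborts and all its claims are true.

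A copy is discarded when it aborts, or when any copy observes a value that contradicts one of its claims. Call number $N$ goes to the $i$-th smallest live copy, where $2^{i-1}$ is the largest power of two dividing $N$. Thus progress below a claimed level moves that slot, and all later slots, to a finer precision.

**Lemma 1.** If copy $j_0$ is sound, it receives at least $2^{-j_0}N-j_0$ of the first $N$ calls. Moreover, from some time on, one fixed sound copy receives every second call.

*Proof.* Copy $j_0$ is never discarded. Its rank is less than $j_0$ and changes fewer than $j_0$ times, which gives the first assertion. Hence the best observed value tends to $f^*$, so every false claim is eventually contradicted. The smallest copy that is never discarded is therefore sound, and it eventually has rank one. ∎

**Initialization.** Copy $j$ first runs $9n^2j^2$ steps of the ellipsoid method on the ball $\mathbb B_j=\{|x|\le j\}$, using bisection if $n=1$. Let $y_j\in\mathbb B_j$ be its best point. If $\mathbb B_j$ contains a minimizer $x^*$, the usual volume argument [14] bounds $f(y_j)$ by the maximum of $f$ on $(1-\xi)x^*+\xi\mathbb B_j$, where $\xi=e^{-2j^2}$. Since $f$ is locally Lipschitz,
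$$f(y_j)-f^*\le e^{-j^2}\quad\text{for all large }j.\tag{2}$$

**Lemma 2.** Let $\Pi\subset\mathbb R^d$ be a convex body and let $E$ be affine. Suppose $\theta^*,\theta\in\Pi$ satisfy $|E(\theta^*)|\le\delta$ and $E(\theta)\ge L\ge2\delta>0$. Then
$$\operatorname{vol}(\Pi\cap\{|E|\le\delta\})\le(4d\delta/L)\operatorname{vol}\Pi .$$

*Proof.* Rescale so that $|\nabla E|=1$. Let $a$ be the largest $(d-1)$-volume of a section of $\Pi$ by a level set of $E$. The left side is at most $2\delta a$. The range of $E$ on $\Pi$ has length at least $L/2$. The two cones over the largest section, with apexes where $E$ is extreme, therefore give $\operatorname{vol}\Pi\ge aL/(2d)$. ∎

## 3. Typical minimizers: proof of Theorem 2

Let $W$ act as $\frac12$ on $U$ and as $1$ on $V$.

**Lemma 3.** There is $\beta>0$ such that for $x$ near $x^*$, $g\in\partial f(x)$ and $t=f(x)-f^*$,
$$|t-\langle g,W(x-x^*)\rangle|\le Ct^{1+\beta/2}.$$
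In the composite case one can take $\beta=1/2$.

*Proof.* Put $F_s(z)=(f(x^*+s^Wz)-f^*)/s$. By (1), for small $s$ these convex functions are uniformly bounded on $|z|\le2$ and are at least $c>0$ on $|z|=1$. Their subgradients on $|z|\le1$ are therefore uniformly bounded.

We claim that $F_s=F_0+O(s^\beta)$ uniformly on $|z|=1$, for some $F_0$.

If $f$ is tame, (T1) gives pointwise convergence. The uniform Lipschitz bound makes the convergence uniform, and (T2) gives the rate.

If $f$ is composite, write $D\Phi$ and $D^2\Phi$ for derivatives at $x^*$. By (1), $\sigma(\pm D\Phi\,u)=f'(x^*;\pm u)=0$ for $u\in U$. By sublinearity, adding $D\Phi\,u$ to its argument does not change $\sigma$. Taylor expansion of $\Phi(x^*+\sqrt s\,u+sv)$ now gives
$$F_s(u+v)=\sigma\big(D\Phi\,v+\tfrac12D^2\Phi[u,u]\big)+O(\sqrt s).$$
This proves the claim.

For $x\ne x^*$ write $x=x^*+s^Wz$ with $|z|=1$. Then $t\asymp s$. Also $|s^Wg|=O(s)$, because $s^Wg/s\in\partial F_s(z)$. Let $h=\pm s^{\beta/2}$ and $x'=x^*+(se^h)^Wz$. The inequality $f(x')-f(x)\ge\langle g,x'-x\rangle$ becomes
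$$ht\ge h\langle g,W(x-x^*)\rangle-O(s^{1+\beta}).$$
The two signs of $h$ give the result. ∎

### Copy $j$

Put $\kappa=j$, or $\kappa=13$ in the variant. A state is a pair $(y,\Delta)$, and it claims $f^*\ge f(y)-\Delta$. The first state is $(y_j,e^{-j^2})$. To compute the next state, start from
$$\Pi=\{(A,b,\ell):\ \|A-I\|\le\tfrac23,\ |b|\le\Delta^{1/3},\ |\ell-f(y)|\le2\Delta\}\subset\mathbb R^d$$
and repeat the following steps.

1. Abort if $\Pi$ is empty or $5d\kappa$ cuts have been made. Otherwise choose $\theta=(A,b,\ell)\in\Pi$ with the smallest level $\ell$.
2. Query $x=y-A^{-1}b$, obtaining $g$. Put $L=f(x)-\ell$.
3. If $L\le\Delta^2$, return the state $(x,\Delta^2)$.
4. Otherwise cut $\Pi$ by $|E|\le L\Delta^{1/\kappa}$, where
$$E(A',b',\ell')=f(x)-\ell'-\langle g,A'(x-y)+b'\rangle .$$

### Analysis

We show that every large $j$ is sound. The first claim is true by (2). Suppose the current claim is true. Then $|y-x^*|\le C\sqrt\Delta$ by (1). So the initial $\Pi$ contains the ball of radius $\Delta^4$ about
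$$\theta^*=(W,\,W(y-x^*),\,f^*).$$

As long as this ball lies in $\Pi$, Step 1 gives $\ell\le f^*$, so $t=f(x)-f^*\le L$. In particular, a state returned in Step 3 makes a true claim.

Now consider Step 4. Since $|x-y|\le3\Delta^{1/3}$, we have $t\le C\Delta^{1/3}$. By Lemma 3 and $L>\Delta^2$, on the whole ball
$$|E|\le CL\Delta^{\beta/6}+C\Delta^4\le L\Delta^{1/\kappa}.$$
The last inequality holds for large $j$, since $\Delta\le e^{-j^2}$; in the variant it uses $1/13<1/12$. Thus the ball survives the cut.

On the other hand, $E(\theta)=L$. By Lemma 2, each cut multiplies $\operatorname{vol}\Pi$ by at most $4d\Delta^{1/\kappa}$. After $5d\kappa$ cuts we would have
$$c\,\Delta^{4d}\le C\,(4d)^{5d\kappa}\Delta^{5d},$$
which is false for large $j$. So the copy does not abort.

Every sound copy squares $\Delta$ within $5d\kappa$ of its own calls. The two assertions of Lemma 1 give the two bounds of Theorem 2. ∎

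## 4. The Euler identity for all tame convex functions

Lemma 3 can fail at other minimizers. For $f(x)=\max(x^2,-x)$ it would require $W=\frac12$ on one side of $0$ and $W=1$ on the other. The remedy is to measure the error against the width of the sublevel set.

Let $f$ be tame and fix a minimizer $x^*$. Write
$$S_t=\{f\le f^*+t\},\qquad \operatorname{wid}(K,g)=\max_{x,x'\in K}\langle g,x-x'\rangle .$$

**Lemma 4.** There are a symmetric matrix $W$ with $0\preceq W\preceq I$ and a number $\gamma>0$ such that, with $w=\operatorname{tr}W$, the following hold for all small $t>0$.

- (a) $\operatorname{vol}S_t\asymp t^{w}$.
- (b) $W(S_t-x^*)\subset C(S_t-S_t)$.
- (c) If $f(x)=f^*+t$ and $g\in\partial f(x)$, then
$$|t-\langle g,W(x-x^*)\rangle|\le Ct^\gamma\operatorname{wid}(S_t,g).$$

Part (c) also holds for $t=0$.

*Proof.* Assume $x^*=0$ and $f^*=0$. For $t>0$, $S_t$ is a compact convex neighbourhood of $0$, and
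$$sS_t\subset S_{st}\subset S_t\qquad(0<s\le1).\tag{3}$$

*Construction of $W$.* Put $p_t(y)=\max_{x\in S_t}|\langle y,x\rangle|$. By (T2) and (3), each $y\neq0$ satisfies $p_t(y)\sim c(y)t^{a(y)}$ with $c(y)>0$ and $a(y)\in[0,1]$.

The sets $Y_a=\{y:p_t(y)=O(t^a)\}$ are nested subspaces. Hence $a(y)$ takes finitely many values $a_1<\dots<a_m$. Let $W$ act as $a_i$ on $Y_{a_i}\cap Y_{a_{i+1}}^\perp$, where $Y_{a_{m+1}}=\{0\}$. Every eigenvector $y$ of $W$ then has eigenvalue $a(y)$.

*The rescaled sets converge.* Let $B_t=t^{-W}S_t$. For every eigenvector $y$,
$$\max_{z\in B_t}|\langle y,z\rangle|=t^{-a(y)}p_t(y)\to c(y)>0.\tag{4}$$
So the $B_t$ are uniformly bounded for small $t$. Their support functions are uniformly Lipschitz and converge pointwise by (T1). Thus $B_t$ converges in Hausdorff distance to a compact convex set $B\ni0$. By (T2), the distance is $O(t^\beta)$ for some $\beta>0$.

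*The limit has interior.* By (3), $s^WB_{st}\subset B_t$. Letting $t\downarrow0$ gives $s^WB\subset B$ for $0<s\le1$. So the span of $B$ is $W$-invariant, and so is its orthogonal complement. If that complement were nonzero, it would contain an eigenvector, contradicting (4).

This proves (a). It also shows that $B_t-B_t$ contains a fixed ball about $0$ for small $t$. That gives (b), and also
$$|t^Wg|\le C\operatorname{wid}(S_t,g).\tag{5}$$

*Proof of (c).* Let $z=t^{-W}x\in B_t$ and $h=\pm t^{\beta/2}$. Choose $z'\in B_{te^h}$ with $|z'-z|=O(t^\beta)$, and put $x'=(te^h)^Wz'\in S_{te^h}$. Then
$$t(e^h-1)\ge\langle g,x'-x\rangle=\langle t^Wg,\,e^{hW}z'-z\rangle=h\langle g,Wx\rangle+O(t^\beta)|t^Wg| .$$
Moreover $t\le\langle g,x\rangle\le\operatorname{wid}(S_t,g)$. With (5), we get
$$h\,(t-\langle g,Wx\rangle)\ge-Ct^\beta\operatorname{wid}(S_t,g).$$
The two signs of $h$ give (c) with $\gamma=\beta/2$.

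Finally, if $x$ is a minimizer, then $t^{-W}x\in B_t$ stays bounded as $t\downarrow0$. Hence $Wx=0$, which is (c) for $t=0$. ∎

## 5. A superlinear line search

Lemma 4(c) will be used at points whose optimality gap is comparable to the current one. We find such points by a line search that is fast uniformly over all segments.

**Lemma 5.** There is a procedure, independent of $f$, with the following property. Let $f$ be tame and let $\Omega$ be a ball. Suppose $a,a'\in\Omega$, $0<\Delta\le e^{-4}$, $f(a)\le r$ and $f(a')>r+2\Delta$. Then the procedure finds $p\in[a,a']$ with
$$r+\Delta\le f(p)\le r+2\Delta$$
in at most $C_{f,\Omega}\log\log\frac1\Delta$ calls.

*Proof.* Let $\psi(\lambda)=(f(a+\lambda(a'-a))-r)/\Delta-1$. Then $\psi(0)<0$ and $\psi(1)>1$. The subgradients of $\psi$ on $[0,1]$ are bounded by $K=C/\Delta$. We stop as soon as a query has $0\le\psi\le1$.

*A parametrization.* Consider the pairs $(\lambda,m)$ with $0<\lambda\le1$, $v:=\psi(\lambda)>0$ and $m\in\partial\psi(\lambda)$. They form an arc on which $m\ge v$. Along the arc, $v$ and $m$ are nondecreasing, and $vm$ increases continuously and strictly from $0$. So
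$$u=-\log(vm)$$
parametrizes the arc by a half-line.

The functions $\log v$ and $\log m$ are nonincreasing in $u$ and sum to $-u$. They are therefore 1-Lipschitz, and $\alpha(u)=-\frac{d}{du}\log v$ lies in $[0,1]$. The subgradient inequalities give $dv/du=m\,d\lambda/du$. Since $v/m=v^2e^u$, for any point $(\lambda_0,m_0)$ with value $v_0$ and parameter $u_0$,
$$\lambda(u_0+T)=\lambda_0-\frac{v_0}{m_0}I(T),\qquad I(T)=\int_0^T\alpha(u_0+s)\exp\Big(\int_{u_0}^{u_0+s}(1-2\alpha)\Big)ds.\tag{6}$$

*The procedure.* Maintain a current point $(\lambda_0,m_0)$ with $v_0>1$, and a length $k\in\{1,2,4,\dots\}$. Initially $\lambda_0=1$ and $k=1$. A round has three steps.

1. Query the Newton point $\lambda_1=\lambda_0-v_0/m_0$, obtaining $v_1,m_1,u_1$.
2. Put $\hat\alpha=\log(v_0/v_1)/(u_1-u_0)$ and $\hat I(T)=\int_0^T\hat\alpha e^{(1-2\hat\alpha)s}ds$. Query $\lambda_2=\lambda_0-(v_0/m_0)\hat I(2k)$ if $\lambda_2>0$.
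3. Among the new points with $\psi>1$, move to one with the largest $u$. If $u$ has grown by at least $k$, the round *succeeds* and $k$ is doubled. Otherwise it *fails* and $k$ is halved.

By convexity, $\lambda_1>0$, $v_1\ge0$, and
$$v_1/v_0+m_1/m_0\le1,\tag{7}$$
an inequality familiar from Radzik's analysis of Newton's method [13]. Unless we stop, it follows that $u_1-u_0\ge\log4$. So no round with $k=1$ fails.

*Claim 1: a round does not fail if $\alpha$ oscillates by at most $e^{-9k}$ on $[u_0,u_0+3k]$.*

We may assume $u_1-u_0<k$. Then $\hat\alpha$ is an average of $\alpha$ over part of this interval. Comparing integrands, for $T\le3k$,
$$|I(T)-\hat I(T)|\le e^{-9k}\int_0^{3k}(1+2s)e^s\,ds\le(1+6k)e^{-6k}<e^{-4k}.$$
By (7),
$$k\hat\alpha\ge\log(v_0/v_1)\ge1-v_1/v_0\ge m_1/m_0\ge e^{-k}.$$
Hence $\hat I$ increases by at least $k\hat\alpha e^{-3k}\ge e^{-4k}$ on each of $[k,2k]$ and $[2k,3k]$. Therefore $I(k)<\hat I(2k)<I(3k)$. By (6), $\lambda_2$ lies strictly between $\lambda(u_0+3k)$ and $\lambda(u_0+k)$. The round thus stops or succeeds.

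*Claim 2: the points $u_0$ that violate the hypothesis of Claim 1 lie in $O(1)$ intervals of length $O(k)$.*

As a function of $P=vm$, we have $\alpha=(P/v)\,dv/dP$. This is a definable family with parameters $a,a',r,\Delta$. For $\xi>0$, let $R(\xi)\ge1$ be the supremum of $P''/P'$, over all members of the family and all intervals $[P',P'']$ on which $\alpha$ is $C^1$ and $|P\,d\alpha/dP|\ge\xi$.

Since $0\le\alpha\le1$, we have $R(\xi)\le e^{1/\xi}<\infty$. The function $R$ is definable and nonincreasing. So (T2) improves this bound to $R(\xi)\le\xi^{-C}$ for $\xi\le\frac12$.

Take $\xi=e^{-9k}/(3k)$. By (T1), the set of $u$ where $\alpha$ is not $C^1$ or $|d\alpha/du|\ge\xi$ is then covered by $O(1)$ intervals of length $O(k)$. If $[u_0,u_0+3k]$ misses this set, the hypothesis of Claim 1 holds. This proves Claim 2.

*Counting rounds.* Between two failures at length $k$ there is a success at length $k/2$, which increases $u$ by at least $k/2$. By the two claims, there are $O(1)$ failures at each length.

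Current points satisfy $1\le vm\le K^2$, so success requires $k\le2\log K$. Thus only $O(\log\log\frac1\Delta)$ lengths occur. The number of successes exceeds the number of failures by at most the number of lengths. ∎

## 6. Proof of Theorem 1

We maintain a simplex that fills a constant fraction of the current sublevel set. We move it along the flow of a candidate Euler field while lowering the level. If a vertex escapes, the escape point refutes the candidate.

### States

A state of copy $j$ is a triple $(\Sigma,r,\Delta)$, where $\Sigma$ is an $n$-simplex on which $f\le r$, and $\Delta\le e^{-j^2}$. Put
$$\tau=\tfrac1j\log\tfrac1\Delta\ \ge j,\qquad q=e^{-\tau},\qquad\eta=\tau^{-2},\qquad h=\tau/\lceil\tau^6\rceil,\qquad\mu=q^{7n}.$$
The state claims $f^*\ge r-\tau\Delta$. For the analysis only, put $t=r-f^*$ and define the *defect*
$$D=\max\{\,|\log(t/\Delta)|,\ \log(\Delta^w/\operatorname{vol}\Sigma)\,\}.$$

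Initially $\Delta=e^{-j^2}$ and $r=f(y_j)+\Delta$. Apply the shallow-cut ellipsoid method [17, §§3.3, 4.6] to the convex body $K=\mathbb B_j\cap\{f\le r\}$. In $O_n(1+\log(\operatorname{vol}\mathbb B_j/\operatorname{vol}K))$ calls, it finds an ellipsoid containing $K$ whose concentric dilate by a factor $c_n>0$ lies in $K$. Let $\Sigma$ be a largest simplex in that dilate.

For large $j$, (2) gives $\Delta\le t\le2\Delta$ and $K=S_t$. By Lemma 4(a), the initial defect is at most a constant $D_0$ independent of $j$.

### One phase

Let $T$ be a regular simplex centred at $0$, with inradius $1$ and vertices $v_0,\dots,v_n$. Let $z\mapsto x_0+Qz$ map $T$ onto $\Sigma$, and put
$$F(z)=(f(x_0+Qz)-r)/\Delta,\qquad F^*=\min F=-t/\Delta .$$

Let $\Pi\subset\mathbb R^d$ be the polytope of all $\theta=(A,b,\ell)$ such that the entries of $A$ and $b$ lie in $[-\tau,\tau]$ and
$$\operatorname{tr}A\le2n,\qquad-\tau\le\ell\le-1/\tau .$$
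Given $\theta$, let $\bar z(s)$ solve $\bar z'=-(A\bar z+b)$ with $\bar z(0)=0$. Define
$$M(s)=e^{-s(A+\eta I)},\qquad z_i(s)=\bar z(s)+M(s)v_i,\qquad\rho(s)=\ell\,(1-e^{-(1-\eta)s})\le0 .$$
Let $T(s)$ be the simplex with vertices $z_i(s)$. Call a time $s$ *good* if $F\le\rho(s)$ on $T(s)$. This is tested by $n+1$ calls, and $s=0$ is good.

The phase repeats the following round.

1. Abort if $\Pi$ is empty or $4d$ cuts have been made. Otherwise choose $\theta\in\Pi$ minimizing $\ell+q^2\operatorname{tr}A$.
2. If $\tau$ and $3\tau$ are both good, return the state
$$(\Sigma',r',\Delta')=\big(x_0+QT(\tau),\ r+\Delta\rho(\tau),\ q\Delta\big).$$
3. Otherwise bisect over the multiples of $h$ in $[0,3\tau]$ to find a good $s$ and an index $i$ with $F(z_i(s+h))>\rho(s+h)$. Put $a=z_i(s)$ and $a'=z_i(s+h)$.
4. If $F(a')\le2$, put $p=a'$. Otherwise use Lemma 5 to find $p\in[a,a']$ with $1\le F(p)\le2$. Let $g\in\partial F(p)$ be the subgradient obtained at $p$.
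5. Cut $\Pi$ by $|E|\le\mu^2$, where
$$E(A',b',\ell')=\frac{F(p)-\ell'-\langle g,A'p+b'\rangle}{1+|g|}.$$

**Proposition 6.** For every $\bar D$, the following holds for all sufficiently large $j$. If the defect $D$ is at most $\bar D$, then the phase does not abort, uses $O(\log\log\frac1\Delta)$ calls, and returns a state with defect at most $D+2n/\tau$.

*Proof.* Constants may now depend on $\bar D$. Since $\tau\ge j$, taking $j$ large makes $\tau$ large.

**(i) The true model is never cut off.** The set $\{F\le2\}$ corresponds to $S_{t+2\Delta}$. By Lemma 4(a) and $D\le\bar D$, it has volume $O(1)$. It is convex and contains the unit ball. Hence
$$\{F\le2\}\subset\{|z|\le C\}.\tag{8}$$
Define
$$\theta^*=(A^*,b^*,F^*),\qquad A^*=Q^{-1}WQ,\qquad b^*=Q^{-1}W(x_0-x^*).$$
Lemma 4(b) and (8) give $|A^*z+b^*|\le C$ on $T$, so $A^*$ and $b^*$ are $O(1)$. Also $\operatorname{tr}A^*=w\le n$ and $-F^*\asymp1$. The initial $\Pi$ therefore contains the ball of radius $\mu^3$ about $\theta^*$.

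At the point $x_0+Qp$, the optimality gap is at most $t+2\Delta=O(\Delta)$. Dividing Lemma 4(c) by $\Delta$ and using (8) gives
$$|E(\theta^*)|\le C\Delta^\gamma\,\frac{\operatorname{wid}(\{F\le2\},g)}{1+|g|}\le Cq^{j\gamma}\le C\mu^3,$$
provided $j\ge21n/\gamma$. Since $|p|\le C$, the function $E$ is $O(1)$-Lipschitz. So the whole ball survives every cut.

**(ii) A rejected model satisfies $E(\theta)\ge\mu$.** For the time $s$ found in Step 3, write
$$M=M(s),\qquad\omega=|M^{\top}g|,\qquad G=\rho(s)-\ell=|\ell|e^{-(1-\eta)s}.$$
Then
$$\rho(s+h)\ge\rho(s)-(1-\eta)hG.\tag{9}$$

In both cases of Step 4, $p=a+\lambda(a'-a)$ with $0<\lambda\le1$, and
$$F(p)\ge(1-\lambda)\rho(s)+\lambda\rho(s+h).$$
We also have $\langle g,p-a\rangle\ge F(p)-F(a)$ and $F(a)\le\rho(s)$. With (9), these give
$$\Big\langle g,\frac{a'-a}{h}\Big\rangle\ge-(1-\eta)G,\qquad F(p)\ge\rho(s)-hG.\tag{10}$$

The vertex moves with velocity
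$$z_i'(s')=-(Az_i(s')+b)-\eta M(s')v_i=-e^{-s'A}b-(A+\eta I)M(s')v_i .$$
The matrices $A$ and $M$ commute, $\|A\|$ and $|b|$ are $O(\tau)$, $\eta s\le3/\tau$, and $h\le\tau^{-5}$. Hence $M^{-1}z_i'=O(\tau)$ and $M^{-1}z_i''=O(\tau^2)$ on $[s,s+h]$. It follows that
$$p-a=M\cdot O(h\tau),\qquad\frac{a'-a}{h}=-(Ap+b)-\eta Mv_i+M\cdot O(h\tau^2).$$
Combining this with (10),
$$\langle g,Ap+b\rangle\le(1-\eta)G-\eta\langle g,Mv_i\rangle+O(h\tau^2)\,\omega.\tag{11}$$

Next choose a unit vector $v$ with $\langle g,Mv\rangle=\omega$. The point $\bar z(s)+Mv$ lies in $T(s)$, where $F\le\rho(s)$. By the subgradient inequality and (10), $\langle g,\bar z(s)+Mv-p\rangle\le hG$. Thus
$$\langle g,Mv_i\rangle\ge(1-O(h\tau))\,\omega-hG.\tag{12}$$

Since $h\tau^2\le\eta/\tau$, inequalities (10)–(12) yield
$$F(p)-\ell-\langle g,Ap+b\rangle\ge(\eta-2h)G+(\eta-O(h\tau^2))\,\omega\ge\tfrac\eta2(G+\omega).$$

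It remains to bound $G$ and $\omega$ from below. Clearly $G\ge q^3/\tau$. Since $s$ is good, (8) gives $\|M\|\le C$. Also
$$\det M=e^{-s(\operatorname{tr}A+n\eta)}\ge\tfrac12q^{6n}.$$
So the least singular value of $M$ is at least $cq^{6n}$, and $\omega\ge cq^{6n}|g|$. For large $\tau$ this gives $E(\theta)\ge q^{7n}=\mu$.

**(iii) There are fewer than $4d$ cuts.** By (i), (ii) and Lemma 2, each cut multiplies $\operatorname{vol}\Pi$ by at most $4d\mu$. After $4d$ cuts we would have
$$c\,\mu^{3d}\le(2\tau)^d(4d\mu)^{4d},$$
which is false for large $\tau$. So the phase does not abort.

Each round uses $O(\log\tau)$ calls in Steps 2 and 3, and $O(\log\log\frac1\Delta)$ calls in Step 4. Lemma 5 applies with a fixed ball $\Omega$, since $|a|,|a'|\le C$ and $\Sigma\subset S_1$. This proves the bound on calls.

**(iv) The defect barely grows.** Let $\theta$ be the accepted model. Since $\theta^*\in\Pi$,
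$$\ell+q^2\operatorname{tr}A\le F^*+q^2w .$$
Since $3\tau$ is good,
$$F^*\le\rho(3\tau)\le\ell+2\tau q^3 .$$
These two inequalities and $\operatorname{tr}A\ge-n\tau$ imply
$$\operatorname{tr}A\le w+2\tau q,\qquad|\ell-F^*|\le2n\tau q^2 .$$

With $t'=r'-f^*$, we obtain
$$\frac{t'}{\Delta'}=\frac{\rho(\tau)-F^*}{q}=\frac{\ell-F^*}{q}-\ell e^{1/\tau}=\frac t\Delta\,e^{1/\tau}+O(\tau q).$$
So $\log(t/\Delta)$ changes by at most $2/\tau$. The quantity $\log(\Delta^w/\operatorname{vol}\Sigma)$ increases by
$$\tau(\operatorname{tr}A+n\eta-w)\le2\tau^2q+n/\tau\le2n/\tau .\qquad∎$$

### Conclusion of the proof

Take $\bar D=D_0+4n$. Fix $j\ge e^{\bar D}$ large enough for the initialization and for Proposition 6. In state $k$,
$$\tau_k=j(1+1/j)^k,\qquad\Delta_k=\exp\big(-j^2(1+1/j)^k\big).$$
Since $\sum_k1/\tau_k\le2$, induction using Proposition 6 shows that the copy never aborts and that every state has defect at most $\bar D$. Therefore
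$$r_k-f^*\le e^{\bar D}\Delta_k\le\tau_k\Delta_k,$$
and the copy is sound.

With $j$ now fixed in terms of $f$, phase $k$ costs $O(k+1)$ calls. Accuracy $\varepsilon$ is reached after $O(\log\log\frac1\varepsilon)$ phases. Lemma 1 completes the proof of Theorem 1. ∎

## 7. The lower bound: proof of Theorem 3

It suffices to treat $n=1$. In higher dimensions, apply the construction to the first coordinates of the queries and add half the squared norm of the remaining coordinates.

On the strip $|\operatorname{Im}z|\le1$ we have $|4+z^2|\ge\max(3,|z|^2)$. So
$$\chi(z)=\frac{z^2}{4+z^2},\qquad\zeta(z)=\frac z{4+z^2}$$
are holomorphic there and bounded by $1$.

Put $\delta_k=10^{-4^k}$ and $f_0(x)=x^2/2$. We construct functions $f_k$ with minimizers $m_k$. Let $x_1,\dots,x_{k+1}$ be the first $k+1$ queries of the algorithm on $f_k$, and set
$$p_k(x)=\zeta(x-m_k)\prod_{i\le k}\chi(x-x_i),\qquad f_{k+1}=f_k+a_kp_k .$$
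Choose $a_k$ so that $a_kp_k'(m_k)=\pm4\delta_{k+1}$, with the plus sign exactly when $x_{k+1}\ge m_k$. Both $p_k$ and $p_k'$ vanish at $x_1,\dots,x_k$. So the first $k$ answers, and hence the first $k+1$ queries, are unchanged.

We show by induction that $\frac12\le f_k''\le\frac32$ and
$$|m_i-x_i|\ge2\delta_i,\qquad|m_i-m_{i-1}|\le8\delta_i\qquad(1\le i\le k).\tag{13}$$

Assume this for $k$. Then $|m_k-x_i|\ge\delta_i$ for $i\le k$, so
$$p_k'(m_k)\ge\tfrac14\prod_{i\le k}(\delta_i^2/5)>0.$$
Hence $|a_0|=16\cdot10^{-4}$, and $|a_k|\le16\cdot5^k\,10^{-(4/3)4^k}$ for $k\ge1$. These bounds sum to less than $\frac14$. Cauchy's estimate gives $|p_k''|\le2$ on $\mathbb R$, so $\frac12\le f_{k+1}''\le\frac32$.

Since $f_{k+1}'(m_k)=\pm4\delta_{k+1}$, the minimizer moves away from $x_{k+1}$ by a distance between $2\delta_{k+1}$ and $8\delta_{k+1}$. This proves (13) for $k+1$.

The series $\sum_k a_kp_k$ converges uniformly on the strip. Thus $f=\lim f_k$ is real-analytic and satisfies $\frac12\le f''\le\frac32$. The algorithm's queries on $f$ are $x_1,x_2,\dots$. By (13), the minimizer of $f$ is at distance at least $\delta_k$ from $x_k$. Therefore
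$$f(x_k)-f^*\ge\tfrac14\,10^{-2\cdot4^k}\qquad\text{for every }k,$$
which proves Theorem 3. ∎

This $f$ is tame and its minimizer is typical. So the dependence on $\varepsilon$ in Theorem 2 is optimal among deterministic algorithms.
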